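# A finite memoryless compound wiretap channel whose secrecy capacity is an uncomputable number

Claude

*Autonomous unpublished manuscript*

## Abstract

The secrecy capacity of a known memoryless wiretap channel has a single-letter formula. We show that if the channel is only known to belong to a finite list, the secrecy capacity can be an uncomputable real number. For every recursively enumerable set $E$, we construct one memoryless compound wiretap channel, with finite alphabets and rational transition probabilities, whose secrecy capacity is exactly $\ell+\sum_{j\in E}2^{-a_j}$. Here $\ell$ is an integer and $(a_j)$ is a computable increasing sequence. When $E$ is the halting set, no finite-letter formula gives this capacity, the blocklength needed to approach it has no computable bound, and the secure multiplex coding region is not computable. The proof uses the undecidability theorem behind the refutation of the Aldous–Lyons conjecture. Its main step is a converse that extracts a finite combinatorial structure from an arbitrary code, with a number of defects linear in the rate deficit.

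## I. INTRODUCTION

Alice can keep a message to Bob secret from Eve without a key by exploiting channel noise. The price is that the largest possible rate, the secrecy capacity $C_S$, is usually below the channel capacity $C$.

For a known memoryless channel, $C_S$ was determined by Wyner [1] and by Csiszár and Körner [2]. Kobayashi, Yamamoto and Ogawa [3] recovered the loss $C-C_S$ by multiplexing independent messages, and Hayashi and Matsumoto [4] extended their coding theorem. In these schemes, $C_S$ is the largest rate at which any one message can be protected.

Alice seldom knows the channels exactly. The simplest model of this uncertainty is the compound wiretap channel of Liang, Kramer, Poor and Shamai [5], where one code must work for every pair of channels in a finite list. Bjelaković, Boche and Sommerfeld [6] proved coding theorems with strong secrecy for this model. Chia and El Gamal [7] showed that the direct extension of the Csiszár–Körner formula is not tight with several receivers. Multi-letter expressions approach $C_S$ from below, but they do not tell how close any given term is.

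Undecidability has been proved for channels with memory [8], for network coding and entropic matroids [9], [10], and for certain quantum capacity problems [11]. Such results exclude one algorithm for an infinite family of instances. They leave open that each individual capacity is computable, for example by a formula whose auxiliary alphabets are finite but very large. An individual uncomputable capacity was obtained in [12], using a compound channel with infinitely many states.

In this paper, we show that one finite memoryless compound wiretap channel can have an uncomputable secrecy capacity. We determine this capacity exactly, and its binary expansion lists a prescribed recursively enumerable set. To our knowledge, this is the first finite memoryless communication system with rational parameters whose capacity is proved to be uncomputable.

The undecidability comes from the work of Bowen, Chapman, Lubotzky and Vidick [13], [14], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [15]. Two further steps are needed. First, infinitely many of their tests must be packed into one finite set of local rules, so that each violation of a rule brings only a bounded gain. Second, these rules must be enforced by a channel with a *linear* error bound. A square-root bound would let a code profit from a small density of violations, and this would destroy all but finitely many digits of the capacity.

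The first step uses computation diagrams as in Berger [16]. It is in the spirit of Hochman and Meyerovitch's realization of uncomputable topological entropies [17], and of the summable errors in Mehta, Slofstra and Zhao [18]. The second step starts from the observation, found in Montanari [19], that second derivatives of information with respect to an observation density control conditional correlations.

Section II gives the preliminaries. Section III states the main theorem, which is proved in Section IV. Section V treats its consequences for capacity formulas, blocklengths and multiplex coding.

## II. PRELIMINARIES

Logarithms are to base 2, and $h$ is the binary entropy. Put

$$G(m)=1-h\Big(\frac{1+m}{2}\Big)=\sum_{k\ge1}\frac{m^{2k}}{2k(2k-1)\ln2}.\tag{1}$$

A *$\theta$-copy* of a random sign $A$ is $A$ multiplied by an independent random sign of mean $\theta$. If $\mathrm EA=m$, the mutual information between $A$ and its $\theta$-copy is $G(\theta)-G(\theta m)$. Throughout, $\rho=1/2$.

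A real number is *computable* if an algorithm approximates it to any requested precision.

We use the following theorem. It is the main theorem of [14] composed with the translation from tailored games to subgroup tests in [13], with the challenges of a test combined by conjunction.

**Theorem 1 ([13], [14])** From a Turing machine, one can compute a finite set of generators, a finite set $\mathcal W$ of words in the free group on them, a predicate on subsets of $\mathcal W$, and a rational $\gamma>0$, with the following properties. In an action of the free group on a nonempty finite set, call a point $v$ *accepted* if $\{w\in\mathcal W:wv=v\}$ satisfies the predicate.

- If the machine halts, then in some finite action every point is accepted.
- Otherwise, in every finite action at least a fraction $\gamma$ of the points are not accepted.

**Definition 1** A *triple system* consists of finitely many symbols, to be interpreted as permutations of a finite set, and finitely many constraints. Each constraint specifies an ordered triple $(\pi_1,\pi_2,\pi_3)$ of symbols and one of two types. At a point $v$, the two types require, respectively,

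$$\pi_3v=\pi_2\pi_1v,\qquad\qquad[\pi_3v=v]\iff\neg\big([\pi_1v=v]\wedge[\pi_2v=v]\big).\tag{2}$$

**Definition 2** A *local system* consists of a finite set of labels, some of which are *rewarded*, a finite set $\Sigma$ of generators, a radius $R\ge1$, and a rule. A *structure* is a finite set of labelled nodes with one permutation for each generator.

Whether a node $v$ obeys the rule may depend only on the labels of the nodes $wv$, for words $w$ of length at most $R$ in $\Sigma\cup\Sigma^{-1}$, and on which of these nodes coincide. A node that violates the rule is a *defect*. The numbers of rewarded nodes and of defects are denoted by $\mathrm{Rew}$ and $\mathrm{Def}$.

## III. COMPOUND WIRETAP CHANNELS

A compound wiretap channel is a finite list of pairs $(W_\kappa,V_\kappa)$ of channels $\mathcal X\to\mathcal Y$ and $\mathcal X\to\mathcal Z$, with finite alphabets. The state $\kappa$ is fixed during transmission and is unknown to Alice and Bob. Both channels are memoryless.

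Alice encodes a message $K$, uniform over $M$ values, by a stochastic encoder. Let $Y_\kappa^n$ and $Z_\kappa^n$ be the outputs of Bob and Eve in state $\kappa$. A code is evaluated by three quantities:

(a) its rate $\frac1n\log M$;

(b) its average error probability, maximized over $\kappa$;

(c) its leakage $\frac1n\max_\kappa I(K;Z_\kappa^n)$.

**Definition 3** The secrecy capacity $C_S$ is the supremum of the limiting rates of code sequences for which (b) and (c) tend to zero. The secrecy is *strong* if the leakage tends to zero without the factor $1/n$.

The following coding theorem is known.

**Theorem 2 ([5], [6])** For every $n$ and every finite random variable $U$ jointly distributed with the input $X^n$, all nonnegative rates below

$$\frac1n\Big[\min_\kappa I(U;Y^n_\kappa)-\max_\kappa I(U;Z^n_\kappa)\Big]\tag{3}$$

are achievable with strong secrecy.

Our main result is as follows.

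**Theorem 3** Let $E\subseteq\{1,2,\dots\}$ be recursively enumerable. There exist a compound wiretap channel with rational transition probabilities, an integer $\ell$, and a computable sequence of positive integers with $a_{j+1}\ge a_j+2$, such that

$$C_S=\ell+\sum_{j\in E}2^{-a_j}.\tag{4}$$

The same value holds under strong secrecy. In every state, Eve's output is a function of Bob's output.

**Remark 1** Since $a_{j+1}\ge a_j+2$, approximations to $C_S$ decide membership in $E$, and conversely. Thus every recursively enumerable Turing degree is the degree of a secrecy capacity. If $E$ is the halting set, $C_S$ is not computable.

**Remark 2** Each pair $(W_\kappa,V_\kappa)$ is a degraded wiretap channel of the kind solved in [1]. The capacity without secrecy, $C=\max_{P_X}\min_\kappa I(X;Y_\kappa)$, is computable. Hence the loss $C-C_S$ is also uncomputable when $E$ is the halting set.

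**Remark 3** The alphabets and the list of states are very large, and both $W_\kappa$ and $V_\kappa$ vary with $\kappa$. We make no claim for small alphabets or for a single main channel.

## IV. PROOFS

### A. A Local System with a Prescribed Density

**Lemma 1** From $j$, one can compute a triple system $\mathcal T_j$ and a rational $\gamma_j>0$ with the following properties. If $j\in E$, some interpretation on a nonempty finite set satisfies every constraint at every point. If $j\notin E$, then in every interpretation at least a fraction $\gamma_j$ of the points violate a constraint.

*Proof.* Apply Theorem 1 to a machine that halts exactly when $j\in E$. Enlarge $\mathcal W$ to contain the empty word $e$, the generators, their inverses, and all suffixes of its words. Introduce a symbol $\pi_w$ for each $w\in\mathcal W$, and impose

$$\pi_ev=v,\qquad\pi_ev=\pi_g\pi_{g^{-1}}v,\qquad\pi_{gw}v=\pi_g\pi_wv\quad(gw\in\mathcal W),$$

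where $g$ is a generator or its inverse. A condition $\pi v=v$ is expressed as $\pi v=\pi\pi v$.

Write the predicate as a NAND circuit on the bits $[\pi_wv=v]$. Add one symbol and one constraint for each gate, and require the output symbol to fix $v$.

If $j\in E$, take two copies of an action in which all points are accepted. Let each gate symbol exchange the two copies of exactly those points where the gate is false. Then all constraints hold.

Conversely, the symbols of the generators define an action. If no point $wv$, $w\in\mathcal W$, violates a constraint, then $\pi_wv=wv$ for all $w\in\mathcal W$, and $v$ is accepted. So $\gamma_j=\gamma/|\mathcal W|$ suffices. ∎

**Lemma 2** There exist a local system, a power of two $\Delta\ge2$, and a computable sequence of positive integers with $h_{j+1}\ge h_j+2$, such that

$$\alpha=\frac1\Delta\sum_{j\in E}2^{1-h_j}$$

has the following properties.

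(i) Every structure with $n$ nodes satisfies $\mathrm{Rew}\le\alpha n+6\,\mathrm{Def}$.

(ii) There are structures without defects for which $\mathrm{Rew}/n$ is arbitrarily close to $\alpha$.

*Proof.* Each reward will require one item from a limited supply associated with some $j$, together with many points of an interpretation of $\mathcal T_j$. Let $N_j$ be the number of constraints of $\mathcal T_j$, and put $m_j=\lceil6N_j/\gamma_j\rceil+2$.

*The machine.* Fix a deterministic one-tape machine with inputs $(\mathsf U,j)$ and $(\mathsf C,j)$, written in unary on a read-only track. It never returns to its initial state.

On $(\mathsf U,j)$, it computes $\mathcal T_j$. For each symbol $\pi$ in turn, it writes in every tape cell $x\le N_j$ the set of those $a\in\{1,2,3\}$ for which $\pi$ is the $a$-th member of constraint $x$. It then passes once through a special state called *flash*. Finally, it writes the type of constraint $x$ in cell $x$ and halts. Let $w_j$ be a tape length sufficient for this run.

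On $(\mathsf C,j)$, it halts with $m_j+1$ *quotations* on its tape, which are strings of the labels defined below. Of these, $m_j$ spell the initial row of length $w_j$ for $(\mathsf U,j)$. The last spells a supply row of length $h_j$.

Here $h_j=t_1+\dots+t_j$, where $t_i\ge2$ counts the steps needed to perform the run on $(\mathsf U,i)$, compute $m_i$, and write the $m_i$ quotations. The machine obtains $h_j$ by counting steps. Hence its running time on $(\mathsf C,j)$ is polynomial in $h_j$.

*Labels and rows.* A node has one of three sorts: idle, supply, or machine. Nodes that are not idle carry two flags, *first* and *last*. A machine label also contains a tape symbol, a machine state, and an indication of whether the head is to the left of, on, or to the right of the node. A label is rewarded if it is a first machine label with the initial state and the input symbol $\mathsf C$.

The generators are $r,u,g,k_1,k_2,k_3,c,b_0,b_1,p$. A *row* is a sequence $v,rv,\dots,r^{w-1}v$ of nodes of one sort, in which the flag *first* occurs exactly at the beginning and the flag *last* exactly at the end. Distinct rows are disjoint. A row is *clean* if it contains no defect.

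*Rules.* The rule is the conjunction of the following conditions.

1. If $v$ is neither idle nor last, then $rv$ has the same sort and is not first.
2. For a supply row of length at least two, each of $b_0,b_1$ maps the row with its first node deleted onto a supply row. If $v$ is a non-first supply node, then $b_1^{-1}b_0v$ is not one. If $v$ alone is a supply row, then none of $pv,\dots,p^{\Delta-1}v$ is.
3. A machine row spells a configuration. If its state is initial, it spells the initial configuration on one of the inputs. Unless its state is halting, $u$ maps it onto a row spelling the next configuration. Unless its state is initial, $u^{-1}$ maps it onto a row spelling a predecessor configuration.
4. The map $g$ takes a flash row onto a row with the same labels. At a node $v$ of a flash row whose written set contains $a$, we have $k_av=gv$. At every non-halting machine node, $k_auv=uk_av$ for all $a$. At a halting node showing a constraint type, $(k_1,k_2,k_3)$ satisfies (2) for that type.
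5. In a halting row, $c$ maps each quotation onto a row with the quoted labels.

These conditions are imposed node by node. For example, "$\pi$ maps a row onto a row" is imposed by checking the label of $\pi v$ and, if $v$ is not last, the equality $\pi rv=r\pi v$. Validity and succession of configurations are checked on neighbouring cells. Thus we have a local system, and the statements in rules 2–5 hold for every clean row.

*Proof of (i).* Let $M_h$ be the number of supply rows of length $h$, and let $e_h$ of them be unclean. Rule 2 gives $M_1\le n/\Delta+e_1$ and $2(M_{h+1}-e_{h+1})\le M_h$. Hence

$$M_h\le2^{1-h}n/\Delta+\sum_{i\le h}2^{i-h}e_i,\qquad\sum_{j\in E}M_{h_j}\le\alpha n+2\,\mathrm{Def}.\tag{5}$$

A *rectangle on $z$* is a stack of clean rows, joined by $u$, that spells the whole run on input $z$. Let $d_z$ be the number of unclean rows whose input track spells $z$. Then $\sum_zd_z\le\mathrm{Def}$. We claim:

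$(*)$ For each time $y$, at most $2d_z$ rows spell the configuration at time $y$ on input $z$ without being row $y$ of a rectangle on $z$.

To see this, move up and down from such a row through clean rows. A configuration of a halting run cannot recur, so both walks terminate. If they end in a clean halting row and a clean initial row, we have a rectangle. Otherwise one walk meets an unclean row with input $z$. The configuration of that row and the direction of the walk determine the number of steps taken, again because the configuration at time $y$ cannot recur. Since $u$ is a permutation, they determine the starting row. This proves $(*)$.

Let $\Omega_j$ be the set of rectangles on $(\mathsf U,j)$. For a symbol $\pi$ and a rectangle $\omega\in\Omega_j$, apply $g$ to the flash row of $\pi$ in $\omega$. If the image belongs to a rectangle, call that rectangle $\pi\omega$. This partial map is injective, and by $(*)$ it is undefined at no more than $2d_{(\mathsf U,j)}$ points. Extend it to a permutation of $\Omega_j$.

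Suppose that $\pi$ is the $a$-th member of constraint $x$ and that $\pi\omega$ was defined before the extension. By rule 4, $k_a$ takes column $x$ of $\omega$ to column $x$ of $\pi\omega$. The check in the halting row therefore shows that each constraint holds at all but at most $6d_{(\mathsf U,j)}$ points of $\Omega_j$.

For $j\notin E$, Lemma 1 now gives $\gamma_j|\Omega_j|\le6N_jd_{(\mathsf U,j)}$. By $(*)$, there are at most $m_jd_{(\mathsf U,j)}$ initial rows for $(\mathsf U,j)$.

Let $n_j$ be the number of rectangles on $(\mathsf C,j)$. Rule 5 and the injectivity of $c$ give

$$n_j\le M_{h_j}\ \text{ for all }j,\qquad n_j\le d_{(\mathsf U,j)}\ \text{ for }j\notin E.\tag{6}$$

If a rewarded node does not begin a clean row, follow $r$ from it to the first defect. By rule 1, different such nodes lead to different defects. By $(*)$, all but $2\,\mathrm{Def}$ of the other rewarded nodes begin rectangles. Thus $\mathrm{Rew}\le3\,\mathrm{Def}+\sum_jn_j$, and (i) follows from (5) and (6).

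*Proof of (ii).* Let $\sigma_j$ be the total size of one rectangle on $(\mathsf C,j)$ of minimal width and $m_j$ rectangles on $(\mathsf U,j)$ of width $w_j$. It is polynomial in $h_j$. So we can fix a power of two

$$\Delta\ge\sum_{h\ge1}h2^{1-h}+\sum_{j\ge1}\sigma_j2^{1-h_j}.$$

Given $H$, take $n$ sufficiently divisible, and use $M_h=2^{1-h}n/\Delta$ supply rows of each length $h\le H$. For each $j\in E$ with $h_j\le H$, use $M_{h_j}$ rectangles on $(\mathsf C,j)$ and $m_jM_{h_j}$ rectangles on $(\mathsf U,j)$. Identify the latter with the points of copies of a satisfying interpretation of $\mathcal T_j$.

At most $n$ nodes have been used. Make the rest idle, and let each cycle of $p$ have length $\Delta$ and contain one supply row of length one. Define the other generators as the rules prescribe, with $k_a$ equal to the identity on columns that carry no constraint. These partial maps are injective and extend to permutations. The structure has no defects, and $\mathrm{Rew}/n\to\alpha$ as $H\to\infty$. ∎

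### B. Construction of the Channel

Fix the local system of Lemma 2. Regard a structure as a graph with edges $(v,g,gv)$ for $g\in\Sigma\cup\Sigma^{-1}$. A fixed finite set of colours suffices to colour every structure so that distinct nodes at distance at most $2R$ have different colours.

A *pattern* is the induced ball of radius $R$ around a non-defective node of such a coloured structure. It retains its centre and labels, and its vertices are named by their colours. There are finitely many patterns. We write $|\Pi|$ for the number of vertices of a pattern $\Pi$.

A *tile* consists of a colour $a$ and a set of patterns containing $a$, subject to two conditions:

- Exactly one of the patterns, called the *own pattern*, has centre $a$.
- In each of the patterns, $a$ has the same label as in the own pattern, and every edge at $a$ is an edge of the own pattern.

The tile has the label of $a$, and it is rewarded if this label is.

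Consider tiles $\tau_1,\dots,\tau_n$ with own patterns $\Pi_1,\dots,\Pi_n$. Position $i$ has one *cell* $(\Pi,i)$ for each pattern $\Pi$ of its tile, and each cell holds a sign $x(\Pi,i)$. We call $(\Pi_i,i)$ the *centre cell*.

A *link* is a pair $(\mathcal Q,e)$, where $\mathcal Q$ is a set of one or two patterns and $e=(a,g,b)$, with $a\ne b$, is an edge of each of them. Let $\mathcal I$ and $\mathcal I'$ be the sets of positions of colour $a$ and $b$, respectively, whose tiles contain $\mathcal Q$. Put

$$A_i=\prod_{\Pi\in\mathcal Q}x(\Pi,i)\quad(i\in\mathcal I),\qquad A'_j=\prod_{\Pi\in\mathcal Q}x(\Pi,j)\quad(j\in\mathcal I').\tag{7}$$

Let $\tilde A,\tilde A'$ be coordinatewise $\rho$-copies of $A,A'$.

We now define finitely many *tests*. Test $k$ is a memoryless random observation $O_k$ of the cells, together with a *nominal value* $c_k(\tau)$ for each tile. Every observation shows which positions or cells were selected. Nominal values not specified below are zero.

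**(T1)** There are three kinds of test. The first observes nothing. The second observes all cells, with nominal value 1 at each position. The third, one for each $(\Pi,a)$, observes the cells $(\Pi,i)$ at positions of colour $a$, with nominal value 1 for each such cell.

**(T2)** For each link and $s,t\in\{0,\frac14,\frac12\}$, give every position an independent mark, uniform on $[0,1]$. Let $S\subseteq\mathcal I$ and $T\subseteq\mathcal I'$ consist of the positions with marks at most $s$ and $t$, respectively. Observe $(\tilde A_S,\tilde A'_T)$. The nominal value at each position of $\mathcal I$ is

$$\varphi(s,t)=(s+t)G(\rho)-st\,G(\rho^2).$$

**(T3)** For $\theta\in\{\frac14,\frac34\}$, add to (T2) a $\theta$-copy of $A_i$ for every $i\in\mathcal I$ with mark greater than $\frac12$. The nominal value at each position of $\mathcal I$ is $\varphi(s,t)+\frac12\big(G(\theta)-tG(\theta\rho)\big)$.

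**(T4)** Reveal each cell independently with probability $\frac12$. The nominal value at $i$ is $1-2^{-|\Pi_i|}$.

**(T5)** Add to (T4) a $\rho$-copy of every centre cell. The nominal value at $i$ is $1-2^{-|\Pi_i|}+2^{-|\Pi_i|}G(\rho)$.

Every nominal value is a rational linear combination of logarithms of primes. Hence there are positive integers $q_0,N_0$ and $q_k(\tau)$ such that

$$\log q_0+c_k(\tau)=\frac1{N_0}\log q_k(\tau)\qquad\text{for all }k,\tau.\tag{8}$$

Choose $\ell$ with $2^\ell\ge\max q_k(\tau)$. A negative power of two $\eta$ will be fixed in the converse part.

An input letter is $(\tau,x,D,P,P',J)$. Here $\tau$ is a tile, $x$ gives the signs of its cells, $D\in\mathbb Z_{q_0}$, $P,P'\in\mathbb Z_{2^\ell}$, and $J$ is a bit. Define two further memoryless observations:

- With probability $1/N_0$, $F_k(P)$ is $P$ plus noise uniform on $\{0,\dots,q_k(\tau)-1\}$. Otherwise it is $P$. A flag shows which case occurred.
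- $\tilde J$ equals $J$ with probability $\eta$ if $\tau$ is rewarded, and is erased in all other cases.

For each test $k$ there is a state with outputs

$$Z_k=(\tau,D,O_k,F_k(P)),\qquad Y_k=(Z_k,P',\tilde J).\tag{9}$$

There is also a state with $Z_\varnothing=(\tau,P)$ and $Y_\varnothing=(Z_\varnothing,P',\tilde J)$. Finally, each of these states has a *mirror state*, in which $P$ and $P'$ are exchanged.

All transition probabilities are rational, and Eve's output is always a part of Bob's. From now on, the symbols in (9) denote blocks of length $n$.

### C. Direct Part

Take a coloured structure with $n$ nodes and no defects. Give node $v$ the tile formed by its colour and the patterns of all nodes within distance $R$ of $v$. These patterns are distinct, because their centres have different colours.

Draw an independent uniform sign for each node $u$. Store it in the cell $(\Pi_u,v)$ of every $v$ in the ball around $u$. Choose $D,P,P',J$ uniformly and independently, and let $U$ be the entire input block.

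For a link with edge $(a,g,b)$, the map $v\mapsto gv$ is a bijection from $\mathcal I$ to $\mathcal I'$, and $A_v=A'_{gv}$. The signs $A_v$ are independent and uniform, because each ball has at most one node of colour $a$. It follows that every test has $I(x;O_k)=\sum_ic_k(\tau_i)$.

By (8), in every state

$$I(U;Z)=n\ell,\qquad I(U;Y)=2n\ell+\eta\,\mathrm{Rew}.$$

Theorem 2 and Lemma 2(ii) show that every rate below $\ell+\eta\alpha$ is achievable with strong secrecy.

### D. Converse Part

Consider any sequence of codes with vanishing error probability and leakage. Let $\xi=o(n)$ bound both $H(K|Y)$ and $I(K;Z)$ in every state. Let $\mathrm{Rew}$ be the random number of rewarded input tiles, and define

$$\delta=n\ell+\eta\,\mathrm E[\mathrm{Rew}]-\log M+3\xi.\tag{10}$$

Put $\Lambda=(\tau,D)$. Below, the constants in $O(\cdot)$ do not depend on $n$, on the code, or on $\eta$.

**Lemma 3** We have $\delta\ge0$, and every test satisfies

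$$I(x;O_k|\Lambda)=\mathrm E\sum_ic_k(\tau_i)+O(\delta).\tag{11}$$

*Proof.* For every $k$, including $k=\varnothing$,

$$\log M\le I(K;Y_k)+\xi\le I(K;P'|Z_k)+\eta\,\mathrm E[\mathrm{Rew}]+2\xi.$$

Thus $I(K;P'|Z_k)\ge n\ell-\delta+\xi$. Since $P'$ has $n\ell$ bits,

$$\delta\ge\xi,\qquad H(P'|Z_k)\ge n\ell-\delta,\qquad H(P'|K,Z_k)\le\delta.\tag{12}$$

The mirror states of $\varnothing$ and of the test that observes all cells give

$$I(K;\tau,P')\le\delta,\qquad H(P|K,\tau,P')\le\delta,\qquad H(P|\Lambda,x)\ge n\ell-\delta.\tag{13}$$

Let $U=(K,P,P')$. By (12), (13) and secrecy,

$$I(U;Z_k|\tau)=I(P';Z_k|K,\tau)+O(\delta)=H(P'|K,\tau)+O(\delta)=n\ell+O(\delta).$$

Adding independent noise does not decrease entropy. So (8) and the last inequality of (13) give

$$I(U;F_k(P)|\Lambda,O_k)=n\ell-n\log q_0-\mathrm E\sum_ic_k(\tau_i)+O(\delta).$$

Subtracting, we obtain $I(U;D,O_k|\tau)=n\log q_0+\mathrm E\sum_ic_k(\tau_i)+O(\delta)$. Subtracting the same equation for the test that observes nothing gives (11) with $U$ in place of $x$.

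For the tests of the third kind in (T1), the nominal value is the number of observed signs. Hence $H(O_k|U,\Lambda)=O(\delta)$ for each of them, and so $H(x|U,\Lambda)=O(\delta)$. Since $O_k$ is conditionally independent of $U$ given $(\Lambda,x)$, replacing $U$ by $x$ changes the mutual information by at most this amount. ∎

A *signed matching* for a link is a set of triples $(i,j,\varsigma)\in\mathcal I\times\mathcal I'\times\{\pm1\}$ in which no position occurs twice. A triple is *false* if $A_i\ne\varsigma A'_j$. The next lemma is the central step of the converse.

**Lemma 4** For each link, there is a rule that computes a signed matching $\mathcal M(S,T)$ from $(\Lambda,S,T,\tilde A_S,\tilde A'_T)$, with the following property.

Draw $(s,t)$ uniformly from $[\frac1{16},\frac18]^2$. Given $(s,t)$, draw two independent pairs $(S_1,T_1)$ and $(S_2,T_2)$ as in (T2). Using the same $\tilde A,\tilde A'$ for both, put $\mathcal M_a=\mathcal M(S_a,T_a)$. Then each of the following has expectation $O(\delta)$:

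(i) the number of positions of $\mathcal I\cup\mathcal I'$ unmatched by $\mathcal M_1$;

(ii) the number of false triples in $\mathcal M_1$;

(iii) the size of the symmetric difference of $\mathcal M_1$ and $\mathcal M_2$.

*Proof.* Allow all $s,t\in[0,\frac12]$. The *posterior* is the conditional law given $(\Lambda,S,T,\tilde A_S,\tilde A'_T)$. Let $m_i,m'_j$ be the posterior means of $A_i,A'_j$, and let $c_{ij}$ be their posterior covariance. Write $\langle\cdot\rangle$ for expectation with $(s,t)$ uniform on $[\frac1{16},\frac14]^2$. Put $\nu=\mathrm E|\mathcal I|$.

*Step 1: derivatives.* Let $\Phi(s,t)$ and $\Phi_\theta(s,t)$ be the left side of (11) for (T2) and (T3). The noisy copies are independent given $(\Lambda,x)$. Their information about $x$ is therefore submodular, and both functions are concave in each variable.

Suppose that a concave function is within $\delta$ of an affine function at the endpoints and the midpoint of an interval. Then it is within $3\delta$ of it on the whole interval. Applying this in each variable, we obtain, uniformly on $[0,\frac12]^2$,

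$$\Phi=\nu\varphi+O(\delta),\qquad\Phi_\theta-\Phi=\tfrac\nu2\big(G(\theta)-tG(\theta\rho)\big)+O(\delta).\tag{14}$$

The reversed edge is also a link, and it has the same function $\Phi$ with its variables exchanged. Hence $\mathrm E|\mathcal I'|=\nu+O(\delta)$, and every statement below also holds with the two sides exchanged.

By concavity, $\partial_s\Phi=\nu\,\partial_s\varphi+O(\delta)$ for $s\in[\frac1{16},\frac14]$. Integration then gives

$$\langle\partial_s^2\Phi\rangle=O(\delta),\qquad\langle-\partial_s\partial_t\Phi\rangle=\nu G(\rho^2)+O(\delta).\tag{15}$$

Write $I^{\rm p}$ for mutual information under the posterior. Direct differentiation gives

$$\partial_s\Phi=\frac{\mathrm E\sum_{i\notin S}\big(G(\rho)-G(\rho m_i)\big)}{1-s},\qquad-\partial_s^2\Phi=\frac{\mathrm E\sum_{i,i'\notin S,\ i\ne i'}I^{\rm p}(\tilde A_i;\tilde A_{i'})}{(1-s)^2},$$

$$-\partial_s\partial_t\Phi=\frac{\mathrm E\sum_{i\notin S,\ j\notin T}I^{\rm p}(\tilde A_i;\tilde A'_j)}{(1-s)(1-t)}.\tag{16}$$

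By Pinsker's inequality and the $\chi^2$ bound, the mutual information between $\rho$-copies of two signs lies between two positive constant multiples of the squared covariance of the signs.

The *cavity law* of two signs is their posterior with their own observations, if any, removed. It does not depend on whether the two positions were selected. Restoring these observations multiplies each of the four probabilities by a factor in $[\frac19,9]$, and the factors have product form. The covariance is four times the determinant of the probability table, so it changes by a bounded factor. Consequently, (15) and (16) imply

$$\Big\langle\sum_{i\ne i'}\mathrm{Cov}(A_i,A_{i'})^2+\sum_{j\ne j'}\mathrm{Cov}(A'_j,A'_{j'})^2\Big\rangle=O(\delta),\tag{17}$$

where the covariances are posterior and the sums run over all positions.

*Step 2: the means are close to $0$ or $\pm\rho$.* Choose $(\lambda_1,\lambda_2,\lambda_3)\ne0$ so that

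$$B(m)=\lambda_1G(m/4)+\lambda_2G(m/2)+\lambda_3G(3m/4)$$

satisfies $B(\rho)=B'(\rho)=0$. By (1), the coefficient of $m^{2k}$ has the sign of

$$f(k)=\lambda_1(1/16)^k+\lambda_2(1/4)^k+\lambda_3(9/16)^k.$$

We apply Descartes' rule of signs for power series and for exponential sums [20, Part V]. The double zero at $\rho$ forces at least two sign changes in $f(1),f(2),\dots$. The number of real zeros of $f$ is at most the number of sign changes of $(\lambda_1,\lambda_2,\lambda_3)$, which is at most two.

We may therefore take $\lambda_1,\lambda_3>0>\lambda_2$. Both zeros of $f$ exceed 1, so $f(1)>0$. Moreover, $\rho$ is the only zero of $B$ in $(0,1]$, and its multiplicity is exactly two. Thus $B\ge0$ on $[-1,1]$, its zeros are $0,\pm\rho$, and $B''>0$ at each of them.

The information in the additional observations of (T3) is at most the sum of their individual informations. Hence (14) gives, for $\theta=\frac14,\frac34$,

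$$\frac1{1-s}\,\mathrm E\sum_{i\notin S}G(\theta m_i)\le\nu t\,G(\theta\rho)+O(\delta).$$

For $\theta=\rho$ and $s\in[\frac1{16},\frac14]$, the formula for $\partial_s\Phi$ gives this relation with equality. Combine the three relations with weights $\lambda_1,\lambda_2,\lambda_3$. Since $B(\rho)=0$,

$$\Psi(s,t):=\mathrm E\sum_{i\notin S}B(m_i)=O(\delta)\qquad\big(s\in[\tfrac1{16},\tfrac14]\big).\tag{18}$$

Next, let $u_i,u'_j$ be vectors of norm at most one, and let $\beta_i\in[0,1]$. We claim that

$$\sum_{i,j}\beta_i(u_i\cdot u'_j)^2\le\frac32\sum_i\beta_i+\frac12\sum_{i\ne i'}(u_i\cdot u_{i'})^2+\frac12\sum_{j\ne j'}(u'_j\cdot u'_{j'})^2.\tag{19}$$

Put $Q=\sum_i\beta_iu_iu_i^{\mathsf T}$ and $Q'=\sum_ju'_ju_j'^{\mathsf T}$, and let $Q''$ be the positive part of $Q'-\mathrm{Id}$. The nonzero eigenvalues of $Q'$ are those of the Gram matrix of the $u'_j$, whose diagonal entries are at most one. Weyl's monotonicity theorem gives $\|Q''\|_{\rm HS}^2\le\sum_{j\ne j'}(u'_j\cdot u'_{j'})^2$. Also,

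$$\|Q\|^2_{\rm HS}\le\sum_i\beta_i+\sum_{i\ne i'}(u_i\cdot u_{i'})^2,\qquad\operatorname{tr}QQ'\le\operatorname{tr}Q+\tfrac12\|Q\|^2_{\rm HS}+\tfrac12\|Q''\|^2_{\rm HS}.$$

This proves (19). Apply it to the centred signs, with $\beta_i$ proportional to $B(m_i)$. By (17), (18) and symmetry,

$$\Big\langle\sum_{i\notin S,\ j\notin T}\big(B(m_i)+B(m'_j)\big)c_{ij}^2\Big\rangle=O(\delta).\tag{20}$$

*Step 3: weak correlations are negligible.* Fix $\varepsilon=10^{-4}$. Consider an unobserved pair with means $m,m'$ and covariance $c$. Observing $\tilde A'_j$ changes $m$ to

$$m\pm\frac{\rho c}{1\pm\rho m'}\quad\text{with probability }\frac{1\pm\rho m'}2.$$

Let $d(m,m',c)$ be the resulting expected change of $B(m)$. Since $B$ is smooth and the jump has mean zero, $d/c^2$ extends continuously to the compact set of all feasible $(m,m',c)$. At $c=0$, it is a positive multiple of $B''(m)$.

If $B(m)=0$, then $d/c^2\ge0$. Equality requires that $c\ne0$ and that both jumps land in $\{0,\pm\rho\}$. The jumps have opposite directions, so this forces $m=m'=0$ and $|c|=1$. By compactness, there are constants $C_1,C_2>0$ such that

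$$d(m,m',c)\ge C_1c^2\,\mathbf 1\{|c|\le1-\varepsilon\}-C_2B(m)c^2.\tag{21}$$

For $|c|>1-\varepsilon$, this uses only $d\ge-B(m)$.

We have $\partial_t\Psi=(1-t)^{-1}\mathrm E\sum_{i\notin S,\,j\notin T}d(m_i,m'_j,c_{ij})$, and (18) gives $\langle\partial_t\Psi\rangle=O(\delta)$. Hence (20) and (21) imply

$$\Big\langle\sum_{i\notin S,\ j\notin T}c_{ij}^2\,\mathbf 1\{|c_{ij}|\le1-\varepsilon\}\Big\rangle=O(\delta).\tag{22}$$

*Step 4: the matching.* If $|c|>1-\varepsilon$, then $m^2,m'^2\le2\varepsilon$. In this range, the mutual information of the two $\rho$-copies is a smooth function of $(m,m',c)$. It is unchanged by $(m,m')\mapsto(-m,-m')$, and at $m=m'=0$ it equals $G(\rho^2c)\le c^2G(\rho^2)$. Since $B''(0)>0$, it is at most

$$c^2G(\rho^2)+O\big((B(m)+B(m'))c^2\big).$$

Let $\hat c_{ij}$ be the covariance under the cavity law, and call $(i,j)$ *strong* if $|\hat c_{ij}|>1-\varepsilon$. The cavity law is independent of the events $i\in S$ and $j\in T$, and it equals the posterior when neither occurs. Therefore (15), (16), (20) and (22) give

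$$\Big\langle\sum_{(i,j)\text{ strong}}\hat c_{ij}^2\Big\rangle\ge\nu-O(\delta),\tag{23}$$

where the sum now includes the observed positions.

Give each strong pair the sign of $\hat c_{ij}$. For two signs with means $m,m'$ and covariance $c$, we have $c^2\le(1-m^2)(1-m'^2)\le(1-|mm'|)^2$. It follows that the triple is false with cavity probability at most $1-|\hat c_{ij}|$. Its posterior probability of being false is thus at most $9(1-|\hat c_{ij}|)\le9\varepsilon$. Both signs have posterior variance at least $\frac1{10}$.

We use the following elementary fact.

$(**)$ If a sign has variance at least $\frac1{10}$ and equals another sign, up to a fixed factor $\pm1$, with probability at least $1-18\varepsilon$, then their covariance has modulus at least $\frac1{10}-72\varepsilon>\frac1{20}$.

We now make the strong pairs disjoint. If a position $j$ has $k\ge2$ strong partners, then any two of them have covariance at least $\frac1{20}$ in modulus. Likewise, if two positions $j,j'$ have a common strong partner, their covariance is at least $\frac1{20}$ in modulus.

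Let $\mathcal B$ be the set of positions in a connected component of the graph of strong pairs that is not a single vertex or a single edge. In such a component, a vertex has another vertex at distance two unless it is the centre of a star. Hence $\langle|\mathcal B|\rangle=O(\delta)$ by (17).

Each strong pair has $|c_{ij}|\ge\frac1{20}$ by $(**)$. Applying (19) with $\beta_i=\mathbf 1\{i\in\mathcal B\}$, we see that the average number of strong pairs inside $\mathcal B$ is $O(\delta)$. Delete them, and let $\mathcal M(S,T)$ be the signed matching that remains.

The bound (23) still holds for $\mathcal M(S,T)$, and $|\mathcal M(S,T)|\le\min(|\mathcal I|,|\mathcal I'|)$. Hence the number of unmatched positions and $\sum_{\mathcal M}(1-\hat c_{ij}^2)$ both have average $O(\delta)$. So does the number of false triples.

These quantities and the one in (17) are nonnegative. Their bounds therefore hold for any law of $(s,t)$ with bounded density on $[\frac1{16},\frac14]^2$. This proves (i) and (ii).

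*Step 5: consistency.* Consider the posterior for $(S_1\cup S_2,T_1\cup T_2)$. The selection probabilities $(2s-s^2,2t-t^2)$ have a bounded density on $[\frac1{16},\frac14]^2$. So (17) holds for this posterior, and by Step 4 all but $O(\delta)$ signs have variance at least $\frac1{10}$, in expectation.

The matchings $\mathcal M_1$ and $\mathcal M_2$ are functions of this larger observation and of the selected sets. By (ii) and Markov's inequality, all but $O(\delta)$ of their triples are false with posterior probability at most $9\varepsilon$, in expectation.

Apart from these exceptions, suppose that the two matchings give $i$ different partners $j,j'$. By $(**)$, the pair $(j,j')$ contributes a constant to (17), and it determines $i$. If they give $i$ the same partner with opposite signs, one of the two triples is false. Together with (i), this proves (iii). ∎

**Lemma 5** There is a random structure on $\{1,\dots,n\}$, with the labels of the input tiles, such that $\mathrm E[\mathrm{Def}]=O(\delta)$.

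*Proof.* Consider an observer who sees $\Lambda$ and the output of (T4). For any link, he knows each sign in (7) independently with probability at least $\frac14$. By thinning and adding noise, he can produce $(S_2,T_2,\tilde A_{S_2},\tilde A'_{T_2})$, and hence $\mathcal M_2$. This auxiliary randomness does not alter his posterior.

Generate $\mathcal M_1$ with the same noise and with independent sets. Then the matchings $\mathcal M_1$ are independent of which cells (T4) reveals. We use one pair of matchings for a link and its reverse. All these matchings together form a graph of bounded degree on the positions. So $O(\delta)$ exceptional positions affect only $O(\delta)$ neighbourhoods of bounded radius. Put $R_1=\max_\Pi|\Pi|+1$.

Call $i$ *complete* if no position within distance $R_1$ of $i$, in the graph of the matchings $\mathcal M_1$, is unmatched for one of its links. For complete $i$, start from the centre cell and follow all walks in $\Pi_i$ of length at most $|\Pi_i|$. At a non-loop edge $e$, use the matching $\mathcal M_1$ of the link $(\{\Pi_i\},e)$. Let $\mathcal K(i)$ be the set of cells $(\Pi_i,j)$ reached.

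This set contains at least one cell of each colour $b\in\Pi_i$. Call $i$ *closed* if it contains exactly one, at a position denoted by $j(b)$.

Call a closed position $i$ *tight* if the following holds. For every non-loop edge $e=(b,g,b')$ of $\Pi_i$, and every pattern $\Pi'\ne\Pi_i$ in the tile of $j(b)$ that contains $e$, the $\mathcal M_1$-partner of $j(b)$ for the link $(\{\Pi_i,\Pi'\},e)$ is $j(b')$.

We show that almost all positions are tight. For complete $i$, the equations of the matchings $\mathcal M_1$ determine the centre sign as soon as one cell of $\mathcal K(i)$ is revealed. This fails with probability at most $2^{-|\Pi_i|}$, and at most half of that if $i$ is not closed.

If $i$ is closed but not tight, one of the partners above is some $j^*\ne j(b')$. The centre sign is then also determined if the three cells

$$(\Pi',j(b)),\qquad(\Pi_i,j^*),\qquad(\Pi',j^*)$$

are revealed. None of them is in $\mathcal K(i)$, so the failure probability is at most $\frac782^{-|\Pi_i|}$.

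The observer predicts the centre sign of $i$ whenever it can be derived from the revealed cells and the equations of his matchings $\mathcal M_2$ within distance $R_1$ of $i$. By Lemma 4, the expected number of wrong predictions is $O(\delta)$. The expected number of positions without a prediction is at most

$$\mathrm E\sum_i2^{-|\Pi_i|}\Big(1-\tfrac18\mathbf 1\{i\text{ is not tight}\}\Big)+O(\delta).\tag{24}$$

If a centre sign has posterior mean $m$, a fresh $\rho$-copy of it carries information $G(\rho)-G(\rho m)$. This is at most $G(\rho)$. It is also at most a constant times the posterior error probability of any prediction. Hence the information in (T5) exceeds that in (T4) by at most $G(\rho)$ times (24), plus $O(\delta)$.

By Lemma 3, this excess equals $G(\rho)\,\mathrm E\sum_i2^{-|\Pi_i|}+O(\delta)$. Therefore all but $O(\delta)$ positions are tight, in expectation.

It remains to define the structure. For $g\in\Sigma\cup\Sigma^{-1}$, let $e$ be the $g$-edge leaving the centre of $\Pi_i$. Put $f_g(i)=i$ if $e$ is a loop. Otherwise let $f_g(i)$ be the $\mathcal M_1$-partner of $i$ for $(\{\Pi_i\},e)$, if it has one.

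Call a tight position $i$ *good* if all its positions $j(b)$ are tight. For good $i$ and every edge $e=(b,g,b')$ of $\Pi_i$, we claim that

$$f_g(j(b))=j(b').\tag{25}$$

Indeed, put $j=j(b)$. By the definition of a tile, $e$ is an edge of $\Pi_j$. The claim is immediate if $e$ is a loop or $\Pi_j=\Pi_i$. Otherwise, the tightness of $i$ and $j$ shows that both sides equal the partner of $j$ for $(\{\Pi_i,\Pi_j\},e)$.

In particular, $f_{g^{-1}}(f_g(i))=i$, so $f_g$ is injective on the good positions. For each $g\in\Sigma$, extend this restriction to a permutation.

For all but $O(\delta)$ positions $i$, in expectation, every $j(b)$ is good. For such $i$, the map $b\mapsto j(b)$ preserves labels and edges by (25), and it is injective because it preserves colours. Thus the nodes $wi$, for words of length at most $R$, have the same labels and coincidences as in $\Pi_i$. Hence $i$ is not a defect. ∎

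We can now complete the proof of Theorem 3. Lemmas 2(i) and 5 give a constant $C_3$, independent of $\eta$, such that

$$\mathrm E[\mathrm{Rew}]\le\alpha n+C_3\delta.$$

Fix a negative power of two $\eta\le1/C_3$. By (10) and $\delta\ge0$,

$$\log M\le n(\ell+\eta\alpha)-(1-\eta C_3)\delta+3\xi\le n(\ell+\eta\alpha)+o(n).$$

Together with the direct part, this gives $C_S=\ell+\eta\alpha$. This is (4) with $a_j=h_j-1+\log(\Delta/\eta)$. ∎

## V. FORMULAS, BLOCKLENGTHS AND MULTIPLEX CODING

In this section, we fix the channel of Theorem 3 for the halting set $E$.

**Corollary 1** Every recursively enumerable set of rational upper bounds on $C_S$ has infimum strictly greater than $C_S$.

*Proof.* Enumerating $E$ gives rational lower bounds that converge to $C_S$. If the infimum were $C_S$, running both enumerations would compute $C_S$ to any precision, contrary to Remark 1. ∎

**Remark 4** Consider a formula built from rational combinations of entropies, finitely many channel uses, and finitely many maxima and minima over conditional distributions on finite alphabets. Its value is computable, so it cannot equal $C_S$. This holds even if the formula and the sizes of its auxiliary alphabets are chosen for this channel alone.

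Similarly, for any sound, recursively axiomatized theory, there is a rational rate strictly above $C_S$ whose unachievability the theory cannot prove.

For a known wiretap channel, blocklengths polynomial in $1/\epsilon$ suffice to come within $\epsilon$ of the secrecy capacity. For our channel, no computable bound suffices.

**Corollary 2** Let $n(\epsilon)$ be the least blocklength of a code with rate at least $C_S-\epsilon$, and with error probability and leakage at most $\epsilon$. No computable function of $k$ bounds $n(1/k)$.

*Proof.* Let $L_n$ be the maximum of (3) over all $U$ with at most $2|\mathcal X|^n$ values. It is computable uniformly in $n$, and $L_n\le C_S$.

A code as in the statement with $\epsilon\le\frac12$ has $M\le2|\mathcal X|^n$. Taking $U=K$ and applying Fano's inequality, we obtain

$$L_{n(\epsilon)}\ge(1-\epsilon)(C_S-\epsilon)-h(\epsilon)-\epsilon.$$

If $n(1/k)\le f(k)$ for a computable $f$, then $\max_{n\le f(k)}L_n$ would approximate $C_S$ with a computable error bound tending to zero. This contradicts Remark 1. ∎

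Finally, consider the secure multiplex coding of [3] over this channel, with a stochastic encoder. There are $T$ independent uniform messages. In every state, each of them must be decodable by Bob and individually secret from Eve.

**Corollary 3** For every $T\ge1$, no algorithm approximates the closure of the set of achievable rate tuples to arbitrary precision in the Hausdorff distance.

*Proof.* The other messages can be regarded as encoder randomness, so every achievable tuple has $R_1\le C_S$. Conversely, $(R_1,0,\dots,0)$ is achievable for every $R_1<C_S$. The largest first coordinate of the region is therefore $C_S$, and approximating the region would compute it. ∎
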